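\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\nh}{\nabla_H}
\newcommand{\deh}{\Delta_H}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\oN}{\overline N}
\newcommand{\FK}{\mathcal F_K}

\begin{document}

\title[The optimal bound for the frequency]{The optimal bound for the frequency of harmonic functions in Carnot groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the Almgren frequency of a harmonic function on a Carnot group of step two can become at small scales, given its mean value $\kappa$ at the unit scale. The worst growth of the mean frequency is linear in $\kappa$ in groups of M\'etivier type, and exponential in $\kappa$ in every other group of step two. No hypothesis on the discrepancy is made. The exponential bound fails in the model filiform group of each step $s\ge 3$.
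\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}\label{S:intro}

Almgren \cite{A} discovered that the \emph{frequency}
\[
N(u,r)=\frac{r\int_{B_r}|\nabla u|^2}{\int_{\p B_r}u^2}
\]
of a harmonic function in $\R^n$ is nondecreasing in $r$. Thus the frequency at one scale controls the frequency at all smaller scales, and with it the doubling constants and the order of vanishing of $u$, see \cite{GLin}. The purpose of this paper is to find the best possible form of this control for a sub-Laplacian on a Carnot group of step two.

A subelliptic frequency was introduced by Garofalo and Lanconelli \cite{GL} in the Heisenberg group, and by Garofalo and Rotz \cite{GR} in any Carnot group $\bG$. We recall it in \eqref{N} below. In \cite{GR} it is shown that this frequency is monotone when the so-called discrepancy of $u$ vanishes, and bounded when the discrepancy satisfies a Dini condition. It is also shown that in a group of M\'etivier type each harmonic function has locally bounded frequency. That proof uses real analyticity, and the bound depends on all the derivatives of $u$. The authors ask what happens in other groups. They also point out that one would like a bound involving only the size of $u$ and of its horizontal gradient on a fixed ball.

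Later, Banerjee \cite{Ban} obtained sharp vanishing orders for Schr\"odinger equations, again under a hypothesis on the discrepancy, and Garofalo \cite{G} discussed the failure of monotonicity. Without a hypothesis on the discrepancy or analyticity of the solutions, the closest results are Bony's theorem \cite{Bo} on unique continuation from open sets and the quantitative estimates of Laurent and L\'eautaud \cite{LL}. These concern a fixed open set of observation, whereas a bound on the frequency must be uniform as that set shrinks to a point.

Since $N(u,\cdot)$ is not monotone, we measure the size of the frequency at the scale $r$ by its mean value
\begin{equation}\label{mean}
\oN(u,r)=\frac1{\log 2}\int_{r/2}^r N(u,s)\,\frac{ds}{s}.
\end{equation}
This is the doubling index of the height of $u$, see \eqref{index}. Our main result is the following.

\begin{thrm}\label{T:main}
Let $\bG$ be a Carnot group of step two. There is $C=C(\bG)$ with the following property. Let $u$ be harmonic near $\overline B_1$, with $u\not\equiv0$ in $B_1$, and set $\kappa=1+\oN(u,1)$. Then
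\begin{equation}\label{main}
\sup_{0<r\le1}\oN(u,r)\le e^{C\kappa},\qquad \sup_{0<r\le 1/2}N(u,r)\le e^{C\kappa}.
\end{equation}
If $\bG$ is of M\'etivier type, then $\oN(u,r)\le C\kappa$ for $0<r\le1$.
\end{thrm}

The exponential in \eqref{main} cannot be improved, and the restriction on the step cannot be removed.

\begin{thrm}\label{T:sharp}
Let $\bG$ be either a group of step $s=2$ which is not of M\'etivier type, or the model filiform group of step $s\ge3$. There is $c>0$ such that, for every large $\kappa$, some harmonic function $u\not\equiv0$ in $B_2$ satisfies
\[
\oN(u,1)\le\kappa,\qquad \limsup_{r\to0^+}\oN(u,r)\ge \exp(c\kappa^{s-1}).
\]
\end{thrm}

Let $\mathcal N(\kappa)$ be the supremum of $\oN(u,r)$ over $0<r\le1$ and over all $u$ with $\oN(u,1)\le\kappa$. A harmonic polynomial which is homogeneous of degree $n$ has $N\equiv n$. Hence the two theorems give a complete dichotomy in step two: as $\kappa\to\infty$,
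\[
\mathcal N(\kappa)\asymp\kappa\quad\text{if $\bG$ is of M\'etivier type},\qquad
\log\mathcal N(\kappa)\asymp\kappa\quad\text{otherwise}.
\]
The linear bound is a short consequence of M\'etivier's theorem \cite{Me} on analytic hypoellipticity. The substance of the paper lies in the exponential case, which already occurs in $\mathbb H^1\times\R$. It rests on the following estimate for the propagation of smallness from a point. Here $j_K(u)$ denotes the size of the derivatives of $u$ of order at most $K$ at the identity $e$, see \eqref{jet}.

\begin{thrm}\label{T:point}
Let $\bG$ have step two, let $\Om\ni e$ be open and connected, and let $E\subset\Om$ be compact. There are $c,C>0$ such that, for every $K\in\mathbb N$ and every harmonic function $u$ with $|u|\le1$ in $\Om$ and $j_K(u)\le e^{-K}$,
\[
\sup_E|u|\le CK^{-c}.
\]
\end{thrm}

For analytic functions one would have $e^{-cK}$ in place of $K^{-c}$. The examples of Theorem \ref{T:sharp} show that outside the M\'etivier class a power of $K$ is the true rate.

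In Section \ref{S:prelim} we fix the notation. In Section \ref{S:height} we compare the frequency with the growth of $\sup_{B_r}|u|$, and we show that monotonicity fails in every non-Abelian Carnot group.

Section \ref{S:wave} contains the central observation. If $u$ is harmonic and $q$ is a polynomial of degree $d$, then the solution of the wave equation with initial datum $qu$, evaluated at $e$, is analytic in time in a strip of width $d^{-1/2}$. Analytic continuation along this strip shows that the product of $u$ and the heat kernel has very small Fourier transform at frequencies below $c(\log K)^2$. In Section \ref{S:heat} we show that on some open set one can divide by the heat kernel. For this we use the contour shift of H.-Q. Li \cite{Li} and a theorem of Agrachev \cite{Ag}. In Section \ref{S:prop} we spread the smallness of the low frequencies through $\Om$, and we prove Theorem \ref{T:point}. The idea of propagating only low frequencies by Holmgren's method goes back to John \cite{Jo}, and it is central in \cite{LL}.

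In Section \ref{S:bounds} we prove Theorem \ref{T:main}. We also obtain a bound in terms of the single number $N(u,1)$, as asked for in \cite{GR}, and a Liouville theorem. Section \ref{S:sharp} is devoted to Theorem \ref{T:sharp}. As in the classical examples of non-analytic solutions \cite{BG}, \cite{Ch}, we superpose dilates of one entire solution. The new point is the choice of a density with many vanishing moments.

\section{Preliminaries}\label{S:prelim}

Let $\bG$ be a non-Abelian Carnot group, with Lie algebra $V_1\oplus\dots\oplus V_s$ and homogeneous dimension $Q$. Let $X_1,\dots,X_m$ be the left-invariant vector fields generated by an orthonormal basis $e_1,\dots,e_m$ of $V_1$, and let $\deh=\sum X_i^2$. Real solutions of $\deh u=0$ are called harmonic. We write $\delta_\la$ for the dilations and $Z$ for their generator. In exponential coordinates $\delta_\la$ is polynomial in $\la$, and we also use it for negative and complex $\la$. If $\Gamma$ is Folland's fundamental solution \cite{F}, we set
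\[
\rho=\Gamma^{1/(2-Q)},\qquad B_r=\{\rho<r\},\qquad S_r=\p B_r.
\]
The Carnot--Carath\'eodory ball of radius $r$ centered at $e$ is denoted by $B^{cc}_r$.

Let $\sigma_H$ be the horizontal perimeter measure and $d\mu=|\nh\rho|\,d\sigma_H$. Following \cite{GR}, we define
\begin{equation}\label{N}
D(r)=\int_{B_r}|\nh u|^2dg,\qquad H(r)=\int_{S_r}u^2d\mu,\qquad N(u,r)=\frac{rD(r)}{H(r)}.
\end{equation}
We also set
\[
h(r)=r^{1-Q}H(r)=\int_{S_1}u(\delta_rg)^2d\mu,\qquad M(r)=\sup_{B_r}|u|.
\]
We need two identities from \cite[Section 3]{GR}. For every smooth $\psi$,
\begin{equation}\label{mv}
(Q-2)\int_{S_1}\psi\,d\mu=\psi(e)+\int_{B_1}\deh\psi\,(\rho^{2-Q}-1)\,dg,
\end{equation}
and for harmonic $u$ one has $h'(r)=2r^{1-Q}D(r)$. Consequently,
\begin{equation}\label{index}
N(u,r)=\frac{rh'(r)}{2h(r)},\qquad \oN(u,r)=\frac12\log_2\frac{h(r)}{h(r/2)}.
\end{equation}
If $u\not\equiv 0$ is harmonic in a ball, then it vanishes on no open subset \cite{Bo}, and $h>0$ by Lemma \ref{L:height} below. The letters $c,C$ denote positive constants, independent of $u$, which may change from line to line.

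Suppose now that $\bG$ has step two. We identify it with $\R^\nu=\R^m\times\R^k$ by the exponential coordinates $g=(z,t)$, and we write $x,y$ for points of $\R^\nu$ when the group law plays no role. The skew-symmetric maps $J(\tau)$ are defined by $\langle J(\tau)z,z'\rangle=\langle[z,z'],\tau\rangle$, and $J(\tau)\neq0$ for $\tau\ne0$. The group is of \emph{M\'etivier type} if $J(\tau)$ is invertible for all $\tau\ne0$. Let $\ve_1,\dots,\ve_k$ be the standard basis of $\R^k$, and let $T_l=\p_{t_l}$. The horizontal left-invariant and right-invariant vector fields are
\[
X_i=\p_{z_i}+\frac12\sum_l\langle J(\ve_l)z,e_i\rangle T_l,\qquad
Y_i=\p_{z_i}-\frac12\sum_l\langle J(\ve_l)z,e_i\rangle T_l.
\]
Since the $T_l$ are central,
\begin{equation}\label{comm}
[\deh,X_j]=2\sum_{i,l}\langle J(\ve_l)e_i,e_j\rangle X_iT_l.
\end{equation}
For a word $I=(i_1,\dots,i_p)$ we write $X_I=X_{i_1}\cdots X_{i_p}$ and $|I|=p$. We set
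\begin{equation}\label{jet}
j_K(u)=\max\{|X_IT^\beta u(e)|:\ |I|+|\beta|\le K\}.
\end{equation}
For a polynomial $q$, we let $\|q\|$ be the sum of the moduli of its coefficients.

The next lemma is a form of the known Gevrey regularity of harmonic functions, see \cite{DZ}.

\begin{lemma}\label{L:gevrey}
Let $\bG$ have step two, and let $E$ be a compact subset of an open set $\Om$. There is $C$ such that, if $u$ is harmonic and $|u|\le1$ in $\Om$, then on $E$
\[
|Z^nu|\le(Cn^2)^n,\qquad |W_1\cdots W_nu|\le(Cn^2)^n
\]
for all $n\ge1$ and all $W_1,\dots,W_n\in\{X_i,\p_{z_i},T_l\}$.
\end{lemma}

\begin{proof}
Each $T_l$ is a combination of commutators $[X_i,X_j]$. By the interior Cauchy estimates recalled in \cite{GR}, any fixed smooth vector field $W$ therefore satisfies $|Wv(g)|\le C\ve^{-2}\sup|v|$. Here $g$ lies in a compact set, $\ve\le1$, $v$ is harmonic in the Carnot--Carath\'eodory ball of radius $\ve$ about $g$, and the supremum is over that ball. The fields $Z$, $Y_i$, $T_l$ preserve harmonicity. Iterating with $\ve=c/n$, we obtain the bound $(Cn^2)^n$ for $Z^nu$ and for all words of length $n$ in the $Y_i,T_l$.

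Each $W_j$ is a combination of the $Y_i,T_l$ with coefficients affine in $z$. Expand $W_1\cdots W_n$ from the right. At each step, either the word in $Y_i,T_l$ gains a letter and the total norm of the coefficients is multiplied by at most $C$, or a coefficient is differentiated and this norm is multiplied by at most $n$. Hence $|W_1\cdots W_nu|\le C^n\max_p n^p(Cn^2)^{n-p}$ on $E$.
\end{proof}

\section{Height and frequency of harmonic functions}\label{S:height}

In this section we relate $h$ and $N$ to the function $M$.

\begin{lemma}\label{L:height}
Let $\bG$ be a Carnot group and $0<\theta<1$. If $u$ is harmonic near $\overline B_r$, then
\[
C^{-1}M(\theta r)^2\le h(r)\le CM(r)^2,\qquad C=C(\bG,\theta).
\]
\end{lemma}

\begin{proof}
The second inequality is obvious. For the first we may take $r=1$. Let $\theta'=(1+\theta)/2$. Since $h'=2r^{1-Q}D$, we have $u(e)^2\le Ch(1)$ and $2(1-\theta')D(\theta')\le h(1)$. Cover the connected set $\overline B_\theta$ by finitely many small balls. On each of them, the mean value inequality and the Poincar\'e inequality \cite{Je} bound the oscillation of $u$ by $CD(\theta')^{1/2}$. Thus $M(\theta)\le|u(e)|+CD(\theta')^{1/2}$.
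\end{proof}

The bound for $N$ obtained in \cite{GR} from a doubling inequality is linear in the doubling constant. We need one which is polynomial in the logarithm of that constant.

\begin{lemma}\label{L:pointwise}
Let $\bG$ have step two and $\la>1$. If $u\not\equiv 0$ is bounded and harmonic in $B_{\la r}$, then
\[
N(u,r)\le C\Big(1+\log\frac{M(\la r)}{M(r/2)}\Big)^3,\qquad C=C(\bG,\la).
\]
\end{lemma}

\begin{proof}
Assume $r=1$ and $M(\la)=1$, and let $\vf(x)=h(e^x)$ for $x\le0$. Then $0\le\vf\le\vf(0)$, and $|\vf^{(n)}|\le(Cn^2)^n$ by the estimate for $Z^nu$ in Lemma \ref{L:gevrey}. Let $n\ge2$ be the least integer with $e^{-n}\le\vf(0)$, and let $P$ be the Taylor polynomial of $\vf$ at $0$ of degree $n-1$. For small $c$ we have $|\vf-P|\le e^{-n}$ on $[-c/n,0]$, so that $|P|\le2\vf(0)$ there. Markov's inequality gives $\vf'(0)=P'(0)\le Cn^3\vf(0)$. By \eqref{index} this means $N(u,1)\le Cn^3$. Finally, $\vf(0)\ge cM(1/2)^2$ by Lemma \ref{L:height}.
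\end{proof}

The following result is not needed later, but it explains why one must look for a substitute for monotonicity. Sums of two homogeneous harmonic polynomials were used for the same purpose in \cite{G}.

\begin{prop}\label{P:nonmono}
In every non-Abelian Carnot group there is a harmonic polynomial whose frequency is strictly decreasing near $r=0$.
\end{prop}

\begin{proof}
We use only functions of the coordinates $(z,t)$ of the first two layers, on which the $X_i$ act as in step two. For $q$ homogeneous of degree two, let $\ell(q)=\int_{B_1}q\,(\rho^{2-Q}-1)dg$. Since $\rho(g^{-1})=\rho(g)$, we have $\ell(t_l)=0$. We claim that $\ell(X_jP)\neq0$ for some $j$ and some harmonic $P$ which is homogeneous of degree three.

If the positive matrix $[\ell(z_iz_j)]$ is not scalar, then $\ell(q)\ne0$ for some traceless quadratic form $q(z)$. Since $m\ge2$, we can write $q=\p_{z_1}P$ with $P(z)$ a harmonic cubic. If the matrix is scalar, then $\ell(q)=c\,\deh q$ for all $q$, with $c>0$. In this case choose $i,j,l$ with $\langle J(\ve_l)e_i,e_j\rangle\ne0$, and add to $z_it_l$ a cubic in $z$ so as to obtain a harmonic $P$. By \eqref{comm}, $\deh X_jP=2\langle J(\ve_l)e_i,e_j\rangle\ne0$. This proves the claim.

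Now \eqref{mv} gives $(Q-2)\int_{S_1}z_jP\,d\mu=2\ell(X_jP)$, and we may assume that this is negative. For $u=z_j+P$ we have $h(r)=ar^2-br^4+b'r^6$ with $a,b>0$. Hence $N(u,r)$ is a rational function equal to $1-(b/a)r^2+O(r^4)$.
\end{proof}

\section{Products of harmonic functions with polynomials}\label{S:wave}

In Sections \ref{S:wave}--\ref{S:bounds} the group $\bG$ has step two. The \emph{weight} of a monomial $z^\alpha t^\gamma$ is $|\alpha|+2|\gamma|$. We denote by $\FK$ the class of harmonic functions $u$ in $\Om$ with $|u|\le1$ and $j_K(u)\le e^{-K}$.

\begin{lemma}\label{L:algebra}
Let $u$ be harmonic, and let $q$ be a polynomial of weight at most $d$, where $d\ge1$. Then
\[
\deh^n(qu)=\sum_{|I|\le d,\ |\beta|\le n}q_{I,\beta}\,X_IT^\beta u,\qquad \sum\|q_{I,\beta}\|\le(Cd)^{n+d}\|q\|,
\]
where the $q_{I,\beta}$ are polynomials of weight at most $d$, and $C=C(\bG)$.
\end{lemma}

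\begin{proof}
Consider a term $q\,X_IT^\beta u$ in which the weight of $q$ plus $|I|$ is at most $d$. Since $T^\beta u$ is harmonic,
\[
\deh(q\,X_IT^\beta u)=(\deh q)X_IT^\beta u+2\sum_i(X_iq)X_iX_IT^\beta u+q\,[\deh,X_I]T^\beta u.
\]
By \eqref{comm}, $[\deh,X_I]$ is a combination, with bounded coefficients, of at most $Cd$ operators $X_{I'}T_l$ with $|I'|=|I|$. So all the new terms satisfy the same constraint, and $|\beta|$ grows by at most one. The second and third terms multiply the total norm of the coefficients by at most $Cd$. The first multiplies it by at most $Cd^2$, but it lowers the weight by two, and so it can be chosen at most $d/2$ times.
\end{proof}

The important feature is the factor $d^n$ in place of the trivial $d^{2n}$. Let $p_\sigma$ be the heat kernel of $\deh$ at time $\sigma$.

\begin{prop}\label{P:wave}
Let $s_0\ge1$ and $\overline{B^{cc}_{2s_0}}\subset\Om$. Fix $\chi\in C_0^\infty(B^{cc}_{2s_0})$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B^{cc}_{s_0}}$. There is $C$ such that
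\[
\Big|\int\chi\,p_\sigma\,u\,e^{i\xi\cdot y}dy\Big|\le C\Lambda^{2Q}e^{-s_0^2/4\sigma}
\]
whenever $\Lambda\ge1$, $|\xi|\le\Lambda$, $\sigma\ge1/\Lambda$, and $u\in\FK$ with $K\ge e^{C\sqrt\Lambda}$.
\end{prop}

\begin{proof}
Let $L=-\deh$, which is self-adjoint on $L^2(\bG)$. Since $\|p_\sigma\|_2=C\sigma^{-Q/4}$, the kernel of $(1+L)^{-Q}$ is in $L^2$. Thus, for $f\in C_0^\infty(\bG)$ and $s\in\R$,
\begin{equation}\label{sob}
|(\cos(s\sqrt L)f)(e)|\le C\|(1+L)^Qf\|_2.
\end{equation}
By the finite speed of propagation \cite{Mel}, the left-hand side vanishes if $f=0$ near $\overline{B^{cc}_{|s|}}$. For a polynomial $q$ of weight at most $d$ we consider the smooth even function
\[
W(s)=\big(\cos(s\sqrt L)(\chi qu)\big)(e).
\]

\emph{Step 1.} We claim that, if $K\ge2d$, then
\begin{equation}\label{Wsmall}
|W(s)|\le(Cd)^{Cd}\|q\|\exp\big(-Ke^{-C\sqrt d}\big),\qquad |s|\le s_0.
\end{equation}
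We may assume $\|q\|=1$. For $|s|\le s_0$ the finite speed of propagation gives
\[
W^{(2n)}(s)=\big(\cos(s\sqrt L)(\chi\deh^n(qu))\big)(e).
\]
By Lemma \ref{L:gevrey} and the inequality $(a+b)!\le2^{a+b}a!\,b!$, on the support of $\chi$ we have
\[
|X_IT^\beta u|\le C^{d+n}d^{2d}(2n)!\qquad\text{for }|I|\le d+2Q,\ |\beta|\le n.
\]
Hence \eqref{sob} and Lemma \ref{L:algebra} give $|W^{(2n)}(s)|\le(Cd)^{3d}(Cd)^n(2n)!$. The odd derivatives vanish at $0$, and we estimate them by integration. Thus there are $\eta=c/\sqrt d$ and $A_d=(Cd)^{Cd}$ such that
\[
|W^{(j)}(s)|\le A_d\,j!\,(2\eta)^{-j},\qquad |s|\le s_0,\ j\ge0.
\]
It follows that $W$ extends holomorphically to the $\eta$-neighborhood of $[-s_0,s_0]$, where $|W|\le2A_d$.

If $2n\le K$, then $d+n\le K$, and Lemma \ref{L:algebra} yields
\[
|W^{(2n)}(0)|=|\deh^n(qu)(e)|\le(Cd)^{n+d}j_K(u)\le A_d(2\eta)^{-2n}e^{-K}.
\]
Summing the Taylor series, we find $|W|\le3A_d2^{-K}$ in the disc of radius $\eta$ about $0$. Now apply the three circles theorem with radii $\eta/4$, $\eta/2$, $\eta$ at the successive centers $0,\pm\eta/4,\pm\eta/2,\dots$ Each application replaces the bound for $|W|/3A_d$ by its square root, and $C\sqrt d$ applications cover $[-s_0,s_0]$. This proves \eqref{Wsmall}.

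\emph{Step 2.} Let $q$ be the Taylor polynomial of $e^{i\xi\cdot y}$ of degree $\lceil C_1\Lambda\rceil$, and let $d=2\lceil C_1\Lambda\rceil$. Then $\|q\|\le e^{\nu\Lambda}$. If $C_1$ is large, on the support of $\chi$ we have
\[
|q-e^{i\xi\cdot y}|\le e^{-s_0^2\Lambda},\qquad |\p^\alpha q|\le C\Lambda^{2Q}\quad\text{for }|\alpha|\le2Q.
\]
By \eqref{sob}, $|W|\le C\Lambda^{2Q}$ on $\R$. By \eqref{Wsmall}, $|W|\le e^{-s_0^2\Lambda}$ on $[-s_0,s_0]$, provided that $K\ge e^{C\sqrt\Lambda}$ with $C$ large. The spectral theorem gives
\[
\int\chi\,p_\sigma\,qu\,dy=\big(e^{-\sigma L}(\chi qu)\big)(e)=\frac1{\sqrt{4\pi\sigma}}\int_\R e^{-s^2/4\sigma}W(s)\,ds,
\]
and this is at most $e^{-s_0^2\Lambda}+C\Lambda^{2Q}e^{-s_0^2/4\sigma}$ in modulus. Since $\int p_\sigma=1$, replacing $q$ by $e^{i\xi\cdot y}$ produces an error of at most $e^{-s_0^2\Lambda}$. As $\Lambda\ge1/\sigma$, the proof is complete.
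\end{proof}

\section{Division by the heat kernel}\label{S:heat}

To remove the factor $p_\sigma$ from Proposition \ref{P:wave} we need an approximate reciprocal which is holomorphic in a set independent of $\sigma$.

\begin{lemma}\label{L:heat}
There exist $g_0\in\bG$, a ball $\mathcal O\subset\C^\nu$ centered at $g_0$, constants $c_0,C_0,\sigma_0>0$, and holomorphic functions $w_\sigma$ on $\mathcal O$, $0<\sigma\le\sigma_0$, such that
\[
|w_\sigma|\le e^{C_0/\sigma}\ \text{ on }\mathcal O,\qquad |w_\sigma p_\sigma-1|\le e^{-c_0/\sigma}\ \text{ on }\mathcal O\cap\R^\nu.
\]
\end{lemma}

\begin{proof}
By \cite{Ag}, the sub-Riemannian exponential map has a regular point, so some normal geodesic is not abnormal. In step two, a normal geodesic has horizontal velocity $e^{sJ(\theta)}z_0$ for some $\theta\in\R^k$ and $z_0\in\R^m$. A horizontal curve with velocity $v(s)$ is abnormal exactly when $J(\tau)v(s)\equiv0$ for some $\tau\ne0$, see \cite{ABB}. We can therefore choose $\theta$ and $z_0$ so that
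\begin{equation}\label{krylov}
J(\tau)J(\theta)^jz_0=0\ \text{ for all }j\ge0\quad\Longrightarrow\quad\tau=0\qquad(\tau\in\R^k).
\end{equation}
After rescaling $\theta$, we may assume $\|J(\theta)\|\le1$.

We use Cygan's formula \cite{Cy},
\begin{equation}\label{cygan}
p_\sigma(g)=c\,\sigma^{-m/2-k}\int_{\R^k}a(\tau)e^{\Phi(\tau,g)/\sigma}d\tau,\qquad a(\tau)=\Big(\det\frac{J(\tau)}{\sin J(\tau)}\Big)^{1/2},
\end{equation}
where $\Phi(\tau,g)=i\langle\tau,t\rangle-\frac14\langle J(\tau)\cot J(\tau)z,z\rangle$, and the scalar product is extended bilinearly. By the partial fraction expansion of the cotangent and the skew-symmetry of $J(\tau)$,
\[
\Phi(\tau,g)=i\langle\tau,t\rangle-\frac{|z|^2}4+\frac12\sum_{j\ge1}\Big(\big\langle(1+J(\tau)/j\pi)^{-1}z,z\big\rangle-|z|^2\Big).
\]
In the tube $\|J(\operatorname{Im}\tau)\|\le1$ the eigenvalues of $J(\tau)$ have real part in $[-1,1]$. Hence $a$ and $\Phi$ are holomorphic near this tube, and $a\neq0$. Moreover, $a$ decays exponentially in the tube, because $|\operatorname{tr}J(\tau)^2|\ge c|\tau|^2-C$ there.

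Let $\tau$ and $g$ be real. Then $1+J(\tau+i\theta)/j\pi=P_j+R_j$, where $P_j=1+iJ(\theta)/j\pi\ge1/2$ is Hermitian and $R_j=J(\tau)/j\pi$ is skew-Hermitian. Set $v=(P_j+R_j)^{-1}z$ and $v_0=P_j^{-1}z$. Using the Hermitian product $(\cdot,\cdot)$, we have $\operatorname{Re}(z,v)=(P_jv,v)$ and $(P_j+R_j)(v_0-v)=R_jv_0$. Therefore
\[
(z,v_0)-\operatorname{Re}(z,v)=(P_j(v_0-v),v_0-v)\ge\frac{|R_jv_0|^2}{2\|P_j+R_j\|^2}.
\]
Summing over $j$, we find
\begin{equation}\label{gap}
\Phi(i\theta,g)-\operatorname{Re}\Phi(\tau+i\theta,g)\ge\frac c{1+|\tau|^2}\sum_{j=1}^m|J(\tau)P_j^{-1}z|^2.
\end{equation}
The same inequality holds with $\la\theta$, $0\le\la\le1$, in place of $\theta$. We can thus shift the contour in \eqref{cygan} to $\R^k+i\theta$.

The products $\prod_{l\le m,\,l\ne j}P_l$, $j=1,\dots,m$, span the polynomials in $J(\theta)$ of degree less than $m$. Hence the vectors $P_j^{-1}z_0$, $j\le m$, span the same complex space as the vectors $J(\theta)^jz_0$, $j\ge0$. By \eqref{krylov}, the right-hand side of \eqref{gap} is at least $c\min\{|\tau|^2,1\}$ for all real $z$ near $z_0$.

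In particular, $\tau\mapsto\operatorname{Re}\Phi(\tau+i\theta,(z_0,t))$ has a nondegenerate maximum at $0$. The gradient of the imaginary part at $0$ is $t$ plus a constant vector, so it vanishes for one real $t=t_0$. Let $g_0=(z_0,t_0)$. Then $i\theta$ is a critical point of $\Phi(\cdot,g_0)$, and the Hessian there has negative definite real part.

Fix a small $\delta>0$, and let $\tilde p_\sigma(g)$ be the part of the shifted integral \eqref{cygan} where $|\operatorname{Re}\tau|\le\delta$. It is an entire function of $g$. For complex $g$ near $g_0$, translate the contour so that it passes through the nearby critical point of $\Phi(\cdot,g)$, and apply Laplace's method, see \cite[Section 2]{Sj}. This gives, uniformly on a complex ball $\mathcal O$ about $g_0$,
\[
\tilde p_\sigma(g)=\sigma^{-\nu/2}e^{S(g)/\sigma}\big(b(g)+o(1)\big)\qquad\text{as }\sigma\to0,
\]
with $S$ and $b$ holomorphic, $|b|\ge c$, and $S(g_0)=\Phi(i\theta,g_0)$. For real $g$ near $g_0$, \eqref{gap} gives
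\[
|p_\sigma(g)-\tilde p_\sigma(g)|\le C\sigma^{-m/2-k}e^{(\Phi(i\theta,g)-c_1)/\sigma}
\]
with $c_1>0$. Shrink $\mathcal O$ so that $|S(g)-\Phi(i\theta,g)|\le c_1/2$ on it. Then $w_\sigma=1/\tilde p_\sigma$ has the required properties.
\end{proof}

\section{Propagation of smallness from a point}\label{S:prop}

In this section we prove Theorem \ref{T:point}. Fix $s_0\ge1$ such that $\mathcal O\cap\R^\nu\subset B^{cc}_{s_0}$ and $s_0^2\ge4(C_0+1)$. Replacing $u$ by $u\circ\delta_{1/\la}$, $\la\ge1$, does not increase $j_K(u)$. We may therefore assume that $\overline{B^{cc}_{2s_0}}\subset\Om$.

For $n\in\mathbb N$ and $A\ge1$ we set
\[
\|\phi\|_{n,A}=\max_{|\alpha|\le n}(An)^{-|\alpha|}\sup|\p^\alpha\phi|.
\]
We will use the following standard facts.
\begin{itemize}
\item[(a)] $\|\phi\psi\|_{n,A+A'}\le\|\phi\|_{n,A}\|\psi\|_{n,A'}$.
\item[(b)] Let $E$ be a compact subset of an open set $\omega$. There is $A$ such that, for every $n$, some $\chi\in C_0^\infty(\omega)$ satisfies $0\le\chi\le1$, $\chi=1$ near $E$, and $\|\chi\|_{n,A}\le1$. See \cite[Theorem 1.4.2]{H}.
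\item[(c)] If $v$ is holomorphic and $|v|\le1$ in a fixed complex neighborhood of a compact set, then $\|v\|_{n,A}\le1$ on that set, with $A$ independent of $v$ and $n$.
\item[(d)] If $\phi$ is supported in a fixed bounded set and $\|\phi\|_{n,A}\le1$, then $|\hat\phi(\xi)|\le C\min\{1,(\nu An/|\xi|)^n\}$. Hence, given $b>0$, for large $\Theta$ we have $\int_{|\xi|>\Theta n}|\hat\phi|\le Ce^{-bn}$ for all $n>\nu$.
\end{itemize}

\begin{dfn}\label{D:neg}
An open set $\omega\Subset\Om$ is \emph{negligible} if for every $A\ge1$ there is $C$ such that
\[
\Big|\int u\phi\,dy\Big|\le Ce^{-n}\|\phi\|_{n,A}
\]
for all $n\in\mathbb N$, all $\phi\in C_0^\infty(\omega)$, and all $u\in\FK$ with $K\ge e^{C\sqrt n}$. We denote by $\Om_0$ the union of the negligible sets.
\end{dfn}

Only large $n$ matter in this definition. Using (a) and a partition of unity built from (b), we see that every open set $\omega\Subset\Om_0$ is negligible. In the next two proofs the constants may depend on $A$, but not on $n$.

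\begin{lemma}\label{L:seed}
The point $g_0$ of Lemma \ref{L:heat} belongs to $\Om_0$.
\end{lemma}

\begin{proof}
Let $\omega\Subset\mathcal O$ be a real ball about $g_0$, and let $\phi\in C_0^\infty(\omega)$ with $\|\phi\|_{n,A}\le1$. Put
\[
b=\max\{2,1/c_0,1/\sigma_0\},\qquad\sigma=1/(bn),\qquad\psi=w_\sigma\phi.
\]
By (a) and (c), $\|\psi\|_{n,A'}\le e^{C_0bn}$ with $A'$ independent of $n$. By (d), we can choose $\Theta\ge b$ so that $\int_{|\xi|>\Theta n}|\hat\psi|\le Ce^{-n}$. With $\chi$ as in Proposition \ref{P:wave}, Lemma \ref{L:heat} and Fourier inversion give
\[
\int u\phi\,dy=O(e^{-n})+(2\pi)^{-\nu}\int\hat\psi(\xi)\int\chi\,p_\sigma\,u\,e^{i\xi\cdot y}dy\,d\xi.
\]
The inner integral is at most $1$ in modulus, so the region $|\xi|>\Theta n$ contributes $O(e^{-n})$. In the remaining region we apply Proposition \ref{P:wave} with $\Lambda=\Theta n$. If $K\ge e^{C\sqrt n}$, this region contributes at most
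\[
Cn^{\nu+2Q}e^{C_0bn}e^{-(C_0+1)bn}\le Ce^{-n}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:holmgren}
Let $\mathcal U\subset\Om_0$ be an open Euclidean ball, let $x_0\in\p\mathcal U\cap\Om$, and let $\mathbf n$ be the inner unit normal at $x_0$. If $\langle X_i(x_0),\mathbf n\rangle\ne0$ for some $i$, then $x_0\in\Om_0$.
\end{lemma}

\begin{proof}
Let $R$ be the radius of $\mathcal U$, and set
\[
\psi(y)=\langle y-x_0,\mathbf n\rangle-\Big(1+\frac1{2R}\Big)|y-x_0|^2.
\]
Then $\psi\le-|y-x_0|^2$ outside $\mathcal U$, and the level sets of $\psi$ are non-characteristic near $x_0$.

We use the linear Cauchy--Kovalevskaya theorem with its estimate, see \cite[Section 9.4]{H}. It says that if $f$ is holomorphic and bounded in a complex ball about a non-characteristic point of a level set, then the solution of $\deh v=f$ with zero Cauchy data is holomorphic and bounded by $C\sup|f|$ in a smaller ball. The smaller ball and $C$ are independent of $f$, and they can be taken the same for all nearby level sets.

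We can thus fix a small $\delta>0$ with the following properties, where $\ve=\delta^2/4$ and $\Sigma=\{\psi=-\ve\}$. The real ball $\{|y-x_0|\le3\delta\}$ lies in $\Om$, and $\Sigma$ is non-characteristic in it. For entire $f$, the solution $v$ with zero Cauchy data on $\Sigma$ is holomorphic in the complex ball of radius $3\delta$ about $x_0$, and it is bounded there by $C$ times the supremum of $|f|$ on the complex ball of radius $1$. Observe that
\[
E_0=\{\delta\le|y-x_0|\le2\delta,\ \psi\ge-2\ve\}
\]
is a compact subset of $\mathcal U$. We will show that $\omega=\{|y-x_0|<\delta,\ \psi>-\ve/2\}$ is negligible.

Let $\phi\in C_0^\infty(\omega)$ with $\|\phi\|_{n,A}\le1$. By (d), for a large integer $\Theta$ the entire function
\[
f(y)=(2\pi)^{-\nu}\int_{|\xi|\le\Theta n}e^{i\xi\cdot y}\hat\phi(\xi)\,d\xi
\]
satisfies $|f-\phi|\le Ce^{-4n}$ on $\R^\nu$, and $|f|\le Ce^{(\Theta+1)n}$ for $|\operatorname{Im}y|\le1$. The corresponding solution $v$ is therefore bounded by $Ce^{(\Theta+1)n}$.

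In a fixed real neighborhood of $\Sigma'=\Sigma\cap\{|y-x_0|\le2\delta\}$ we have $\phi=0$, and so $|f|\le Ce^{-4n}$ there. Apply the two constants theorem on half-discs in the complex lines $\zeta\mapsto x+\zeta x'$, with $x,x'$ real. It gives $|f|\le Ce^{-3n}$ in a complex neighborhood of $\Sigma'$ which is independent of $n$. Now apply the Cauchy--Kovalevskaya theorem in small balls about the points of $\Sigma'$. By uniqueness, there is $\eta\in(0,\ve/2)$, independent of $n$, such that
\begin{equation}\label{vsmall}
|v|+|\nabla v|\le Ce^{-3n}\qquad\text{on }\{|y-x_0|\le2\delta,\ |\psi+\ve|\le\eta\}.
\end{equation}

Let $n'=(\Theta+3)n$, and take two cut-off functions as in (b), of order $n'+2$. The first, $\chi_1$, equals $1$ near $\{|y-x_0|\le\delta\}$ and is supported in $\{|y-x_0|<2\delta\}$. The second, $\chi_2$, equals $1$ near the compact set $\{\psi\ge-\ve\}$ and is supported in $\{\psi>-\ve-\eta\}$. Since $u$ is harmonic,
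\[
0=\int u\,\deh(\chi_2\chi_1v)=\int u\,\chi_1\chi_2f+\int u\,[\deh,\chi_2](\chi_1v)+\int u\,\chi_2[\deh,\chi_1]v.
\]
The first term on the right is $\int u\phi+O(e^{-4n})$. The second is $O(n^2e^{-3n})$ by \eqref{vsmall}. In the third, the test function is supported in $E_0$, and (a) and (c) give
\[
\|\chi_2[\deh,\chi_1]v\|_{n',A'}\le Cn^2e^{(\Theta+1)n}
\]
with $A'$ independent of $n$. Since $E_0$ has a negligible neighborhood, the third term is $O(n^2e^{-2n})$ as soon as $K\ge e^{C\sqrt{n'}}$. Thus $|\int u\phi|\le Ce^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:point}]
The set $F=\Om\setminus\Om_0$ is closed in $\Om$. By Lemma \ref{L:holmgren}, whenever a Euclidean ball in $\Om\setminus F$ touches $F$, its normal at the point of contact is orthogonal to all the $X_i$. By \cite[Th\'eor\`eme 2.1]{Bo}, this implies that $F$ contains every integral curve of $X_i$ in $\Om$ which meets it. By Chow's theorem, $F$ is empty or equal to $\Om$. Lemma \ref{L:seed} now gives $\Om_0=\Om$.

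Fix an open set $\omega$ with $E\subset\omega\Subset\Om$, and take $\chi$ as in (b), of order $n$. Let $j=\lfloor\sqrt n\rfloor$. By Lemma \ref{L:gevrey}, $|\p^\alpha(\chi u)|\le(A_1n)^j$ for $|\alpha|=j$, with $A_1$ independent of $n$. Hence $|\widehat{\chi u}(\xi)|\le C(\nu A_1n/|\xi|)^j$. With $\Theta=e^2\nu A_1$ and $n$ large, we obtain
\[
\int_{|\xi|>\Theta n}|\widehat{\chi u}|\,d\xi\le Cn^\nu e^{-2j}\le Ce^{-\sqrt n}.
\]
For $|\xi|\le\Theta n$ we have $\|\chi e^{-i\xi\cdot y}\|_{n,A+\Theta}\le1$. Since $\omega$ is negligible, $|\widehat{\chi u}(\xi)|\le Ce^{-n}$ for these $\xi$, provided that $K\ge e^{C\sqrt n}$. Under this condition Fourier inversion gives $\sup_E|u|\le Ce^{-\sqrt n}$. We conclude by taking the largest admissible $n$. Bounded values of $K$ are covered by enlarging $C$.
\end{proof}

\section{Local and global bounds on the frequency}\label{S:bounds}

We first turn Theorem \ref{T:point} into a doubling inequality at all scales.

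\begin{prop}\label{P:doubling}
Let $0<\theta<1$ and $\kappa\ge1$. Let $u\not\equiv0$ be bounded and harmonic in $B_1$, with $M(1)\le e^\kappa M(\theta)$. Then
\[
\log\frac{M(r)}{M(r/2)}\le e^{C\kappa},\qquad0<r\le1,
\]
where $C=C(\bG,\theta)$. If $\bG$ is of M\'etivier type, $e^{C\kappa}$ can be replaced by $C\kappa$.
\end{prop}

\begin{proof}
Assume $M(1)=1$, and let $K=\lceil e^{C_1\kappa}\rceil$. If $C_1$ is large, the conclusion of Theorem \ref{T:point} with $\Om=B_1$ and $E=\overline B_\theta$ contradicts $M(\theta)\ge e^{-\kappa}$. Hence $j_K(u)>e^{-K}$. Lemma \ref{L:gevrey}, applied to $u\circ\delta_r$, gives $r^{2K}j_K(u)\le(CK^2)^KM(r)$. Therefore
\begin{equation}\label{lower}
M(r)\ge\Big(\frac r{CK}\Big)^{2K},\qquad0<r\le1.
\end{equation}
Let $c>0$ be small. If $r\ge cK^{-3}$, then \eqref{lower} gives $\log(M(r)/M(r/2))\le CK\log K$, which is enough.

If $r<cK^{-3}$, let $P$ be the Euclidean Taylor polynomial of $u$ at $e$ of degree $4K-1$. The ball $B_r$ lies in a Euclidean ball of radius $Cr$ about $e$. By Lemma \ref{L:gevrey} and \eqref{lower},
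\[
\sup_{B_r}|u-P|\le(CKr)^{4K}\le M(r/2).
\]
Bernstein's growth inequality for the polynomial $P\circ\delta_r$, whose degree is less than $4K$, gives $\sup_{B_r}|P|\le C^K\sup_{B_{r/2}}|P|$. Thus $M(r)\le(2C^K+1)M(r/2)$. This proves the first assertion.

Suppose now that $\bG$ is of M\'etivier type, so that harmonic functions are real analytic \cite{Me}. Apply Baire's theorem in the Banach space of bounded harmonic functions on $B_1$. It shows that they all extend holomorphically to a fixed complex neighborhood of $\overline B_\theta$, with the bound $CM(1)$. A chain of three circles inequalities then gives, for each fixed $r_0>0$,
\begin{equation}\label{chain}
M(r_0)\ge e^{-C\kappa}M(1),\qquad C=C(\bG,\theta,r_0).
\end{equation}
Moreover, there is $r_1\in(0,1)$ such that
\[
M^*(r)=\sup\{|u(\delta_\zeta g)|:\ g\in B_1,\ \zeta\in\C,\ |\zeta|\le r\}
\]
is well defined for $r\le r_1$, and $M^*(r_1)\le CM(1)$. By scaling, $M(r)\le M^*(r)\le CM(r/r_1)$ for $r\le r_1$. By Hadamard's theorem, $\log M^*$ is convex in $\log r$. Using \eqref{chain}, we find for $r\le r_1$
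\[
\frac{M(r)}{M(r/2)}\le C\frac{M^*(r)}{M^*(r_1r/2)}\le C\frac{M^*(r_1)}{M^*(r_1^2/2)}\le e^{C\kappa}.
\]
For $r\ge r_1$ the same bound follows directly from \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:height} and \eqref{index},
\[
M(3/4)^2\le Ch(1)\le C4^\kappa h(1/2)\le C4^\kappa M(1/2)^2.
\]
Apply Proposition \ref{P:doubling} to $u\circ\delta_{3/4}$, with $\theta=2/3$. It bounds $\log(M(r)/M(r/2))$ for $r\le3/4$ by $e^{C\kappa}$, and by $C\kappa$ in the M\'etivier case. For $r\le1/2$ the bound on $N(u,r)$ now follows from Lemma \ref{L:pointwise} with $\la=3/2$. The bounds on $\oN(u,r)$ follow from
\[
\oN(u,r)\le C+\log_2\frac{M(r)}{M(r/4)},
\]
which is a consequence of Lemma \ref{L:height}. For $1/2<r\le1$ the monotonicity of $h$ gives $\oN(u,r)\le\oN(u,1)+\oN(u,1/2)$.
\end{proof}

Since $\theta$ is arbitrary in Proposition \ref{P:doubling}, the frequency at a single radius also controls the frequency at all smaller radii. This yields a stronger form, in step two, of the Liouville theorem in \cite{GR}, where $N$ is assumed bounded on all of $(0,\infty)$.

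\begin{cor}\label{C:single}
Let $\bG$ have step two. There is a function $\Psi$, depending only on $\bG$, such that $N(u,1)\le\kappa$ implies $N(u,r)\le\Psi(\kappa)$ for $0<r<1$. Consequently, a harmonic function $u\not\equiv 0$ in $\bG$ with $\liminf_{R\to\infty}N(u,R)<\infty$ is a polynomial.
\end{cor}

\begin{proof}
Normalize $h(1)=1$, so that $D\le\kappa$ and $h'\le2^Q\kappa$ on $[1/2,1]$. With $\theta=1-2^{-Q-1}/(1+\kappa)$ we have $h(\theta)\ge1/2$. Hence $N(u,r)\le2^Q\kappa$ for $r\ge\theta$. Let $\theta'=(1+\theta)/2$. By Lemma \ref{L:height}, $M(\theta')\le C_\kappa M(\theta)$. Proposition \ref{P:doubling} for $u\circ\delta_{\theta'}$ and Lemma \ref{L:pointwise} with $\la=\theta'/\theta$ then bound $N(u,r)$ for $r\le\theta$. By scaling, the hypothesis of the last assertion makes $N(u,\cdot)$ bounded on $(0,\infty)$, and \cite[Section 5]{GR} applies.
\end{proof}

\section{Optimality of the exponential bound}\label{S:sharp}

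The \emph{model filiform group} of step $s$ has coordinates $(x,y_0,\dots,y_{s-1})$, of weights $1,1,2,\dots,s$, and horizontal vector fields
\[
X_1=\p_x,\qquad X_2=\sum_{j=0}^{s-1}\frac{x^j}{j!}\,\p_{y_j}.
\]
For $s=3$ it is the Engel group. We begin with an entire solution which oscillates in the top layer and grows only exponentially.

\begin{lemma}\label{L:U}
Let $\bG$ and $s$ be as in Theorem \ref{T:sharp}. There are a complex-valued solution of $\deh U=0$ in $\bG$ and a point $g_1$ such that $|U|\le Ce^{C\rho}$ and $U(\delta_\la g_1)=e^{i\la^s}$ for all $\la\in\R$.
\end{lemma}

\begin{proof}
Let $s=2$. Choose $\tau\ne0$ and a unit vector $e_0\in\ker J(\tau)$. Set $S=\sqrt{-J(\tau)^2}$ and $\beta=(\frac12\operatorname{tr}S)^{1/2}$, and define
\[
U(z,t)=\exp\Big(i\langle\tau,t\rangle-\frac14\langle Sz,z\rangle+\beta\langle z,e_0\rangle\Big).
\]
On this function $\deh$ acts as $\Delta_z-\frac14|J(\tau)z|^2+i\langle J(\tau)z,\nabla_z\rangle$. We have $Se_0=0$ and $|Sz|=|J(\tau)z|$, and $J(\tau)z$ is orthogonal to $Sz$ and to $e_0$. Hence $\deh U=(\beta^2-\frac12\operatorname{tr}S)U=0$. We take $g_1=(0,\tau/|\tau|^2)$.

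Let $s\ge3$. By a theorem of Christ \cite{Ch}, due to Pham The Lai and Robert \cite{PR} for $s=3$, there are $\zeta\in\C$ and a bounded function $f\not\equiv0$ on $\R$ with $f''=(x^{s-1}-\zeta)^2f$. Then
\[
U_0=f(x)\exp\big(i(s-1)!\,y_{s-1}-i\zeta y_0\big)
\]
solves $\deh U_0=0$. We take $U(g)=U_0(g'g)/U_0(g')$, where $U_0(g')\ne0$, and we let $g_1$ be the central element with $y_{s-1}=1/(s-1)!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
Fix $a>1$ such that $|U(\delta_\la g)|\le Ce^{(a-1)|\la|}$ for $g\in B_2$ and $\la\in\R$. Dilating $g_1$, we find $g_*\in B_{1/4}$ and $\vartheta>0$ with $U(\delta_\la g_*)=e^{i\vartheta\la^s}$. Let $b=\pi/(4a)$, so that $|\tanh(b\xi)|\le1$ for $|\operatorname{Im}\xi|\le a$. For a large parameter $\la_0$ we set
\[
\xi_0=s\vartheta\la_0^{s-1},\qquad K=\lfloor e^{b\xi_0/2}\rfloor,
\]
\[
F_0(\xi)=\exp\Big(i\la_0(\xi-\xi_0)-\frac{(\xi-\xi_0)^2}{\xi_0}\Big),\qquad F(\xi)=F_0(\xi)\tanh^K(b\xi).
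\]
Let $\hat F(\la)=\int_\R F(\xi)e^{-i\la\xi}d\xi$. Shifting the contour to $\operatorname{Im}\xi=\pm a$, we obtain $|\hat F(\la)|\le e^{2a\la_0}e^{-a|\la|}$. Therefore
\[
v(g)=\int_\R U(\delta_\la g)\hat F(\la)\,d\la
\]
solves $\deh v=0$ in $B_2$, and $|v|\le Ce^{2a\la_0}$ there.

Since $F$ vanishes to order $K$ at $0$, we have $\int\la^j\hat F(\la)d\la=0$ for $j<K$. For $g\in B_1$, the function $\la\mapsto U(\delta_\la g)$ differs from its Taylor polynomial of degree $K-1$ by at most $C_K|\la|^Ke^{(a-1)|\la|}$ on $\R$. It follows that
\begin{equation}\label{order}
\sup_{B_r}|v|=O(r^K)\qquad\text{as }r\to0.
\end{equation}

We next bound $|v(g_*)|$ from below. We have
\[
\hat F_0(\la)=\sqrt{\pi\xi_0}\,e^{-i\la\xi_0}e^{-\xi_0(\la-\la_0)^2/4}.
\]
The phase $\vartheta\la^s-\xi_0\la$ is stationary at $\la_0$. At $\la=\la_0+x/\sqrt{\xi_0}$, with $x$ fixed, it differs from its value at $\la_0$ by $O(1/\la_0)$. By dominated convergence,
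\[
\Big|\int_\R e^{i\vartheta\la^s}\hat F_0(\la)\,d\la\Big|\longrightarrow2\pi\qquad\text{as }\la_0\to\infty.
\]
For $\xi\ge\xi_0/2$, the function $1-\tanh^K(b\xi)$ and its derivative are $O(Ke^{-b\xi_0})=O(e^{-b\xi_0/2})$. On all of $\R$ they are bounded independently of $K$, by Cauchy's estimate. The $H^1$ norm of $F_0$ is at most a power of $\la_0$ on $\R$, and at most $e^{-\xi_0/4}$ times a power of $\la_0$ on $\{\xi<\xi_0/2\}$. Thus $\|F-F_0\|_{H^1(\R)}\to0$, and so $\|\hat F-\hat F_0\|_{L^1}\to0$. We conclude that $|v(g_*)|\ge1$ for large $\la_0$.

Let $u$ be the real part of a unimodular multiple of $v$, chosen so that $u(g_*)\ge1$. By Lemma \ref{L:height},
\[
\oN(u,1)\le C+\log_2\frac{M(1)}{M(1/4)}\le C\la_0.
\]
On the other hand, \eqref{order} gives $h(r)=O(r^{2K})$, and by \eqref{index} this forces $\limsup_{r\to0}\oN(u,r)\ge K$. Since $K\ge\exp(c\la_0^{s-1})$, the theorem follows by taking $\la_0=\kappa/C$.
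\end{proof}

\begin{rmrk}
For $s=2$ the function $u/M(2)$ is bounded by $1$ in $B_2$, vanishes to order $K$ at $e$, and is at least $K^{-C}$ at $g_*$. Hence the rate in Theorem \ref{T:point} is optimal, up to the value of $c$, in every group of step two which is not of M\'etivier type.

Since $N(u,r)\le\oN(u,1)$ for some $r\in[1/2,1]$, the same examples show that in these groups the function $\Psi$ of Corollary \ref{C:single} grows at least exponentially. We have not determined its exact growth. Nor have we determined the best bound for the pointwise frequency in groups of M\'etivier type, where our proof gives $N(u,r)\le C\kappa^3$ for $r\le1/2$.
\end{rmrk}

\end{document}
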